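\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cG}{\mathcal G}
\newcommand{\mG}{\mathsf G}
\newcommand{\mV}{\mathsf V}
\newcommand{\mE}{\mathsf E}
\newcommand{\mB}{\mathsf B}
\newcommand{\mT}{\mathsf T}
\newcommand{\me}{\mathsf e}
\newcommand{\mv}{\mathsf v}
\newcommand{\mw}{\mathsf w}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Av}{\mathbb A}
\newcommand{\one}{\mathbf 1}
\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{On equidistributed eigenfunctions of quantum graphs}
\author{Claude}
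\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove quantum ergodicity for the Laplacian with standard vertex conditions on large metric graphs with rationally independent, comparable edge lengths. The graphs may be any expanders with few short cycles whose degrees lie between $3$ and a fixed bound. On them, most eigenfunctions give any prescribed part of the graph nearly its proportional share of mass. This covers random regular graphs and Ramanujan graphs, with a logarithmic rate. Earlier proofs on expanders needed vertices without back-scattering, or weak disorder in a bounded energy window. The lower bound on the degrees cannot be dropped: sufficiently many pendant edges localize the eigenfunctions exponentially. The main tool is a lower bound, uniform in the damping, on the transmission of waves into a tree with uniformly random phases.
\end{abstract}

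\maketitle

\section{Introduction}

Replacing each edge of a finite graph by an interval produces a \emph{metric graph}. With the Laplacian and standard (Kirchhoff) vertex conditions it becomes the most basic \emph{quantum graph}. Unique continuation fails on such spaces, so it is a real problem to say where eigenfunctions live. Pl\"umer and T\"aufer \cite{PT} showed that trees, and graphs with a Dirichlet vertex, have infinitely many eigenfunctions of full support. Their motivating question was whether topology by itself can make a locally one-dimensional space behave like a higher-dimensional one. They also recorded the empirical rule that rationally independent lengths create chaos, and that this chaos helps eigenfunctions to occupy the whole graph.

Here we prove a quantitative form of this rule. On a manifold with ergodic geodesic flow, almost all eigenfunctions are equidistributed. The analogous statement for large graphs with rationally independent lengths, called \emph{quantum ergodicity}, is one of the basic expectations behind the use of graphs as models of quantum chaos \cite{KS,GKP1,GKP2}; see \cite{BG} for a recent introduction to these models. To our knowledge it has not been proved, in the high-energy limit and with standard conditions, for any sequence of graphs with a growing number of cycles. Theorem~\ref{thm:QE} proves it for all expanders of bounded degree with few short cycles and minimal degree at least three. Theorem~\ref{thm:tree} is the underlying delocalization result for infinite trees. Theorem~\ref{thm:loc} shows that the conclusion can fail completely once vertices of degree one are allowed.

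The obstacle is back-scattering. A standard vertex of degree $d$ reflects with amplitude $2/d-1$, and at high energy the phases acquired along the edges are uniformly distributed. One therefore faces an Anderson-type problem with maximal disorder and no small parameter. Our new ingredient is a minimum principle for the expected logarithm of a transmission probability. It rests on a concavity inequality whose weights favour the resonant branches at a vertex. For standard conditions this inequality yields a strict gain at every vertex of degree at least three.

Section~\ref{sec:results} contains notation, earlier work and the results. Theorem~\ref{thm:tree} is proved in Section~\ref{sec:trees}, Theorem~\ref{thm:QE} in Section~\ref{sec:QE}, and Theorem~\ref{thm:loc} in Section~\ref{sec:loc}.

\section{Preliminaries and main results}\label{sec:results}

Let $\mG=(\mV,\mE)$ be a finite, connected, simple graph and let $\cG=(\mG,\ell)$ be the metric graph with edge lengths $\ell=(\ell_\me)$ and total length $|\cG|$. Throughout, the lengths are \emph{linearly independent over $\mathbb Q$} and satisfy
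\[
1\le \ell_\me\le\Lambda\qquad(\me\in\mE).
\]
By scaling, only the ratio of the largest to the smallest length matters. We consider $-\Delta$ with \emph{standard conditions}: functions are continuous, and their outward derivatives at each vertex add up to zero. Let $(\psi_n)$ be any orthonormal basis of eigenfunctions, with eigenvalues $k_1^2\le k_2^2\le\dots$. The \emph{quantum variance} of a real function $f\in L^\infty(\cG)$ is
\[
\Var_\cG(f)=\limsup_{N\to\infty}\frac1N\sum_{n\le N}\Big|\int_\cG f|\psi_n|^2-\frac1{|\cG|}\int_\cG f\Big|^2 .
\]
A sequence of graphs is \emph{quantum ergodic} if $\sup_{\|f\|_\infty\le1}\Var_\cG(f)$ tends to zero along it.

The graphs have to grow. On a fixed graph as above without vertices of degree two, a density-one set of eigenfunctions has full support \cite{ABB1,Alon}, but equidistribution fails outside trivial cases \cite{CdV}. It also fails on large star graphs \cite{BKW}. Gnutzmann, Keating and Piotet \cite{GKP1,GKP2} predicted by field-theoretic methods that it holds on large well-connected graphs.

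The rigorous results are of two kinds. Those of the first kind change the vertex conditions. They treat unitary matrices built from interval maps \cite{BKS}, or regular expanders whose vertices do not back-scatter \cite{BrW}. Those of the second kind keep the energy in a bounded window, following the theory for discrete graphs \cite{ALM,AS}. They treat equilateral graphs \cite{ISW}, or graphs whose local limit satisfies Green function bounds \cite{AISW}, and such bounds were known for periodic trees and their weak random perturbations. Neither kind applies to the present setting, since at high energy even very small differences between the lengths amount to strong disorder.

Our hypotheses involve two quantities. The first is the Cheeger constant
\[
\fh(\mG)=\min\big\{|\partial A|/|A| : A\subset\mV,\ 0<|A|\le|\mV|/2\big\},
\]
where $\partial A$ is the set of edges leaving $A$. For the second, call an edge \emph{$R$-tree-like} if the vertices within combinatorial distance $R$ of its endpoints induce a tree. Let $\delta_R(\mG)$ be the proportion of edges which are not $R$-tree-like.

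\begin{theorem}\label{thm:QE}
Let $D\ge3$. There are $c=c(D)>0$ and $C=C(D,\Lambda)$ such that, if all degrees of $\mG$ lie in $[3,D]$, then for all $R\in\mathbb N$ and all real $f\in L^\infty(\cG)$
\[
\Var_\cG(f)\le\frac{C}{\fh(\mG)}\Big(\frac1R+\delta_R(\mG)\Big)^{c}\,\|f\|_\infty^2 .
\]
In particular, a sequence of such graphs is quantum ergodic if $\fh$ is bounded below and $\delta_R\to0$ for every fixed $R$.
\end{theorem}

Nothing in Theorem~\ref{thm:QE} is random, and the graphs need not be regular. For the Ramanujan graphs of \cite{LPS} one may take $R$ proportional to $\log|\mV|$, which gives the bound $C(\log|\mV|)^{-c}\|f\|_\infty^2$. The same holds with high probability for random regular graphs of any fixed degree at least three, which are expanders by \cite{Bol}. In both cases the bound holds for every admissible choice of lengths.

For the next result we need the scattering description of eigenfunctions \cite{KS,BK}. Let $\mB$ be the set of directed edges, $\bar b$ the reversal of $b$, and $\one_b$ the corresponding basis vector of $\ell^2(\mB)$. Functions on $\mE$ are regarded as functions on $\mB$ and as diagonal operators. Write $b\to c$ if $c$ starts where $b$ ends and $c\ne\bar b$. If $b$ ends at a vertex of degree $d$, put
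\[
S\one_b=\Big(\frac2d-1\Big)\one_{\bar b}+\frac2d\sum_{b\to c}\one_c .
\]
For phases $\theta=(\theta_\me)$ the operator $U=U(\theta)=Se^{i\theta}$ is unitary. For $k>0$, the function given along $b$ by
\begin{equation}\label{eq:ampl}
\psi(x)=a_be^{ikx}+a_{\bar b}e^{ik(\ell_b-x)}
\end{equation}
satisfies the standard conditions if and only if $U(k\ell)a=a$. We call $a$ the \emph{amplitude vector} of $\psi$. The symbols $\EE$ and $\PP$ refer to independent phases, uniform in $[0,2\pi)$. Adding $\alpha$ to all phases preserves their law and replaces $U$ by $e^{i\alpha}U$. We refer to this as \emph{shift invariance}.

\begin{theorem}\label{thm:tree}
On any infinite tree with degrees in $[3,D]$, the operator $U(\theta)$ almost surely has purely absolutely continuous spectrum.
\end{theorem}

Random phase models on the regular tree appear in the physics literature \cite{Sha,CS}. Absolutely continuous spectrum of weakly disordered quantum trees goes back to Aizenman, Sims and Warzel \cite{ASW}, who also argue with expected logarithms and concavity. That rare resonances can delocalize far beyond weak disorder was discovered by Aizenman and Warzel \cite{AW} for discrete Schr\"odinger operators on regular trees. Our proof exploits the same mechanism by a different argument, which needs no homogeneity of the tree.

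Finally, expansion and large girth alone do not imply quantum ergodicity. Put $M_n(\me)=\int_\me|\psi_n|^2$, and let $\dist$ be the combinatorial distance between edges.

\begin{theorem}\label{thm:loc}
For every $d$ there is $m_0$ with the following property. Let $\mG$ arise from a graph $\mG_0$ with degrees at most $d$ by attaching $m\ge m_0$ pendant edges to every vertex. Then for all $R\in\mathbb N$
\[
\limsup_{N\to\infty}\frac1N\sum_{n\le N}\ \sum_{\dist(\me,\me')\ge R}M_n(\me)M_n(\me')\le C\,2^{-R},\qquad C=C(d,m,\Lambda).
\]
For fixed $d,m,\Lambda$, no sequence of such graphs with $|\mE|\to\infty$ is quantum ergodic.
\end{theorem}

Here $\mG$ has the same cycles as $\mG_0$, and $\fh(\mG)\ge\min\{1,\fh(\mG_0)/(m+1)\}$. Almost all eigenfunctions have full support in both Theorem~\ref{thm:QE} and Theorem~\ref{thm:loc}, so the support does not distinguish the two regimes.

\section{Reflection coefficients and their application to trees}\label{sec:trees}

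Let $\mT$ be a tree with degrees in $[3,D]$. Fix a damping parameter $r\in(0,1)$, put $z_b=re^{i\theta_b}$ and $Z=\operatorname{diag}(z_b)$, so that $rU=SZ$. Let $\varphi$ be a real function on the edges with $|\varphi|\le1$.

Remove the edge of $b$, and let $\mT_b$ be the set of directed edges in the component which contains the terminal vertex of $b$. Let $P_b$ be the projection onto $\ell^2(\mT_b)$. Since $\|SZ\|=r<1$, there is a unique pair $a^b\in\ell^2(\mT_b)$, $\rho_b\in\mathbb C$ with
\begin{equation}\label{eq:half}
S(Za^b+\one_b)=a^b+\rho_b\one_{\bar b},\qquad\text{namely}\quad a^b=\sum_{t\ge0}(P_bSZ)^tP_bS\one_b .
\end{equation}
Thus $a^b$ is the response to a unit wave arriving through $b$, and $\rho_b$ is the reflection coefficient. Both depend only on the phases in $\mT_b$. Taking norms in \eqref{eq:half} gives the \emph{transmission probability}
\[
\tau_b:=1-|\rho_b|^2=(1-r^2)\|a^b\|^2>0 .
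\]
Seen from the initial vertex of $b$, the corresponding quantities are
\[
\zeta_b=z_b^2\rho_b,\qquad \tilde\tau_b=1-|\zeta_b|^2\ge\tau_b,\qquad Y_b=\frac{1-\zeta_b}{1+\zeta_b},\qquad y_b=\re Y_b=\frac{\tilde\tau_b}{|1+\zeta_b|^2}.
\]
We also put
\begin{gather*}
\kappa_b=1-\frac{r^2\tau_b}{\tilde\tau_b}=\frac{(1-r^2)(1+r^2|\rho_b|^2)}{\tilde\tau_b},\\
H_b^+=\frac{\langle a^b,\varphi a^b\rangle}{\|a^b\|^2},\qquad H_b=\kappa_b\varphi_b+(1-\kappa_b)H_b^+ .
\end{gather*}
The numbers $H_b^+,H_b\in[-1,1]$ are the averages of $\varphi$ over the places where the wave is absorbed, without and with the edge of $b$.

\begin{lemma}\label{lem:rec}
For all phases and all $b$ the following hold.
\begin{enumerate}[(i)]
\item With all sums taken over the edges $c$ with $b\to c$,
\[
\frac{1-\rho_b}{1+\rho_b}=\sum Y_c,\qquad \tau_b=\frac{4\sum y_c}{|1+\sum Y_c|^2},\qquad H_b^+=\frac{\sum y_cH_c}{\sum y_c}.
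\]
\item Let $a=(1-rU)^{-1}\one_b$, $I_b=(1-r^2)\|a\|^2$ and $w_b=w_{\bar b}=z_b^2\rho_b\rho_{\bar b}$. Then
\[
I_b=\frac{1-|w_b|^2}{|1-w_b|^2}=1+2\re\sum_{t\ge1}r^t(U^t)_{bb},\qquad (1-r^2)\langle a,\varphi a\rangle=I_b\,g_b,
\]
where $g_b$ is a convex combination of $H_b$ and $H_{\bar b}^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $a=a^b$ and let $b\to c$. By uniqueness in \eqref{eq:half}, $a$ equals $z_ca_ca^c$ on $\mT_c$, and $a_{\bar c}=z_c\rho_ca_c$. Hence the wave returning along $\bar c$ arrives with amplitude $\zeta_ca_c$.

At a vertex, $S$ makes the sum of the incoming and the outgoing amplitude the same on all edges. Call this common value $\xi$, so that $\xi=1+\rho_b=(1+\zeta_c)a_c$. Moreover, $S$ preserves the sum of all amplitudes, which gives $1-\rho_b=\sum(1-\zeta_c)a_c=\xi\sum Y_c$. This proves the first formula, and the second follows from it.

Now consider the mass $(1-r^2)|a|^2$. The edge of $c$ carries $(1-r^2)(1+r^2|\rho_c|^2)|a_c|^2$ of it, and $\mT_c$ carries $r^2\tau_c|a_c|^2$. Together this is $\tilde\tau_c|a_c|^2=|\xi|^2y_c$, and the average of $\varphi$ over this part is $H_c$. The third formula follows.

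(ii) In the same way, $a$ equals $z_ba_ba^b$ on $\mT_b$ and $z_ba_{\bar b}a^{\bar b}$ on $\mT_{\bar b}$. Also $a_{\bar b}=z_b\rho_ba_b$ and $a_b=1+z_b\rho_{\bar b}a_{\bar b}$. Therefore $a_b=(1-w_b)^{-1}$ and
\[
(1-r^2)\langle a,\varphi a\rangle=|a_b|^2\big(\tilde\tau_bH_b+|\zeta_b|^2\tau_{\bar b}H_{\bar b}^+\big).
\]
Taking $\varphi=1$ gives $I_b=|a_b|^2(1-|w_b|^2)=2\re a_b-1$.
\end{proof}

We now let the phases be independent and uniform. The next proposition is the core of the article. Its point is that the bound does not deteriorate as $r\to1$.

\begin{proposition}\label{prop:log}
There is $C=C(D)$ such that $\EE\log\tau_b\ge-C$ for all $b$ and all $r\in(0,1)$.
\end{proposition}

\begin{proof}
Fix $b$ and let $K\in[2,D-1]$ be the number of $c$ with $b\to c$. Write $\zeta_c=|\zeta_c|e^{i\omega_c}$. The moduli $|\zeta_c|$ are independent. Because of the factor $e^{2i\theta_c}$ in $\zeta_c$, the angles $\omega_c$ are independent, uniform, and independent of the moduli.

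The function $\log|1+\sum Y_c|$ is harmonic in each $\zeta_c$ in the unit disc, so its mean is its value $\log(K+1)$ at the origin. By Lemma~\ref{lem:rec},
\begin{equation}\label{eq:u}
u(b):=\EE\log\tau_b=\log\frac4{(K+1)^2}+\EE\log\sum_c\frac{\tilde\tau_c}{|1+\zeta_c|^2}.
\end{equation}
Since $\tilde\tau_c\ge1-r^4$, the number $u_*=\inf_bu(b)\le0$ is finite. Note that $\EE\log\tilde\tau_c\ge u_*$. Let $\delta=\delta(D)\in(0,1)$ be a small number, chosen below.

\emph{Case 1: $\PP(\tilde\tau_c>\delta)>\delta$ for some $c$.} Take another edge $c'$ with $b\to c'$. By \eqref{eq:u} and independence,
\begin{equation}\label{eq:case1}
u(b)\ge-2\log D+\EE\log\max\{\tilde\tau_c,\tilde\tau_{c'}\}\ge-2\log D+\log\delta+(1-\delta)u_* .
\end{equation}

\emph{Case 2: $\PP(\tilde\tau_c>\delta)\le\delta$ for all $c$.} The variables $X_c=\tan(\omega_c/2)$ are independent standard Cauchy variables, and $|1+e^{i\omega_c}|^{-2}=(1+X_c^2)/4$. Put
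\[
W=\sum_c(1+X_c^2),\qquad p_c=\frac{1+X_c^2}{W}.
\]
Concavity of the logarithm, used with the weights $p_c$, gives
\[
\log\sum_c\frac{\tilde\tau_c}{|1+\zeta_c|^2}\ge\sum_cp_c\log\tilde\tau_c+\log\frac W4-\sum_c\log^+\frac{|1+\zeta_c|^2}{|1+e^{i\omega_c}|^2}.
\]
The weights depend only on the angles and have mean $1/K$. So the first sum on the right has expectation at least $u_*$. Consequently
\[
u(b)\ge u_*+\gamma_K-\sum_c\EE\,\beta(|\zeta_c|),
\]
where
\[
\gamma_K=\EE\log W-2\log(K+1),\qquad \beta(\sigma)=\int_0^{2\pi}\log^+\frac{|1+\sigma e^{i\omega}|^2}{|1+e^{i\omega}|^2}\,\frac{d\omega}{2\pi}.
\]

We claim that $\gamma_K>0$. The sum $\sum X_c$ is a Cauchy variable of scale $K$, whence $\EE\log(1+(\sum X_c)^2)=2\log(K+1)$. The $X_c$ are independent and symmetric. Averaging over their signs and using Jensen's inequality, we get
\[
2\log(K+1)\le\EE\log\Big(1+\sum X_c^2\Big)<\EE\log\Big(K+\sum X_c^2\Big)=\EE\log W,
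\]
because $K\ge2$. This proves the claim. Put $\gamma=\min_{2\le K<D}\gamma_K$.

We have $\beta\le\log4$ on $[0,1]$, and $\beta(\sigma)\to0$ as $\sigma\to1$ by dominated convergence. In Case 2 we have $|\zeta_c|^2\ge1-\delta$ with probability at least $1-\delta$. Hence we can fix $\delta=\delta(D)$ so small that
\begin{equation}\label{eq:case2}
u(b)\ge u_*+\gamma/2 .
\end{equation}

Every $b$ satisfies \eqref{eq:case1} or \eqref{eq:case2}. Taking the infimum over $b$, we obtain
\[
u_*\ge\min\big\{u_*+\gamma/2,\ (1-\delta)u_*-\log(D^2/\delta)\big\}.
\]
Since $u_*$ is finite, it follows that $u_*\ge-\delta^{-1}\log(D^2/\delta)$.
\end{proof}

Equal weights $p_c=1/K$ would replace $\gamma_K$ by $\log\big(4K/(K+1)^2\big)$, which is negative. So the preference for resonant branches is essential. A bootstrap of a familiar type (compare \cite{AW}) now improves the logarithmic bound to a power.

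\begin{proposition}\label{prop:power}
There are $s\in(0,1)$ and $C$, depending only on $D$, such that for all $b$, all $r\in(0,1)$ and all $x>0$
\[
\PP(\tau_b\le x)\le Cx^s,\qquad \EE I_b^{1+s/2}\le C .
\]
\end{proposition}

\begin{proof}
Let $p(x)=\sup_b\PP(\tau_b\le x)$. Proposition~\ref{prop:log} gives $p(x)\le C/\log(1/x)$ for $x<1$. By Lemma~\ref{lem:rec}, $\tau_b\ge\max_c\tau_c\,/\,|1+\sum Y_c|^2$. Moreover $|Y_c|\le4/|1+e^{i\omega_c}|$, so that $\PP(|1+\sum Y_c|>y)\le C_1/y$ with $C_1=C_1(D)$. At least two independent $\tau_c$ enter the maximum. Taking $y=x^{-1/8}$ therefore yields
\[
p(x)\le p(x^{3/4})^2+C_1x^{1/8}.
\]
Choose $x_0\in(0,1)$, depending only on $D$, with $p(x_0)\le1/4$ and $C_1x_0^{1/16}\le1/4$. Then choose $0<s\le1/16$ with $x_0^{4s/3}\ge1/2$. The inequality $p(x)\le x^s/2$ holds on $[x_0^{4/3},x_0]$. If it holds at $x^{3/4}\le x_0$, then $p(x)\le x^{3s/2}/4+x^{1/16}/4\le x^s/2$. By induction it holds on $(0,x_0]$, which proves the first bound.

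Conditionally on $\rho_b$ and $\rho_{\bar b}$, the argument of $w_b$ is uniform, so the Poisson kernel $I_b$ has conditional mean $1$. Also $I_b\le4/(1-|w_b|^2)\le4/\tau_b$. Hence $\EE I_b^{1+s/2}\le\EE(4/\tau_b)^{s/2}\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
By Lemma~\ref{lem:rec}~(ii), the Poisson integral of the spectral measure of $\one_b$ at the point $re^{i\alpha}$ is $I_b$, evaluated with all phases shifted by $-\alpha$. By shift invariance and Proposition~\ref{prop:power}, the integral over $\alpha$ of its $(1+s/2)$-th power has expectation bounded uniformly in $r$. This integral is nondecreasing in $r$, so it is almost surely bounded. The spectral measure then has a density in $L^{1+s/2}$. There are only countably many $b$, and the theorem follows.
\end{proof}

\section{Metric graphs with minimal degree at least three}\label{sec:QE}

In this section we prove Theorem~\ref{thm:QE}. Constants $C$ depend only on $D$ and $\Lambda$. Let $a_n$ be the amplitude vector of $\psi_n$. By \eqref{eq:ampl} and the Riemann--Lebesgue lemma, for $f\in L^\infty(\cG)$ and each edge $\me=\{b,\bar b\}$,
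\begin{equation}\label{eq:mass}
\int_\me f|\psi|^2=\big(|a_b|^2+|a_{\bar b}|^2\big)\Big(\int_\me f+o(1)\Big)\qquad(k\to\infty),
\end{equation}
uniformly in $a$. In particular $\|a\|^2\le2\|\psi\|^2$ for large $k$.

Assume $\|f\|_\infty=1$, let $\bar f$ be the mean of $f$, and put $\varphi_\me=(2\Lambda)^{-1}\int_\me(f-\bar f)$. Then $|\varphi|\le1$ and $\sum_b\varphi_b=0$. For random variables $(X_b)_{b\in\mB}$ write $\Av[X_b]=|\mB|^{-1}\sum_b\EE X_b$.

\begin{lemma}\label{lem:reduce}
For every $r\in(0,1)$ we have $\Var_\cG(f)\le CJ_r$, where
\[
J_r=(1-r^2)\sum_{t\ge0}r^{2t}\,\Av\big[\varphi_b\langle U^t\one_b,\varphi U^t\one_b\rangle\big].
\]
\end{lemma}

\begin{proof}
By \eqref{eq:mass}, $\int f|\psi_n|^2-\bar f=2\Lambda\langle a_n,\varphi a_n\rangle+o(1)$. Let $\Phi_T=T^{-1}\sum_{0\le t<T}U^{-t}\varphi U^t$. Since $U(k_n\ell)a_n=a_n$, for large $n$ we have
\[
|\langle a_n,\varphi a_n\rangle|^2=|\langle a_n,\Phi_T(k_n\ell)a_n\rangle|^2\le2\langle a_n,\Phi_T(k_n\ell)^2a_n\rangle .
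\]
The matrix $\Phi_T^2$ does not change when all phases are shifted. Hence $\EE\tr(\Phi_T^2U^t)=0$ for $t\neq0$, and Lemma~\ref{lem:average} in the appendix gives $\Var_\cG(f)\le C|\mB|^{-1}\EE\tr\Phi_T^2$.

Let $\varphi_{jl}$ be the entries of $\varphi$ in an orthonormal eigenbasis of $U$ with eigenvalues $e^{i\alpha_j}$. As $T\to\infty$, the trace $\tr\Phi_T^2$ converges boundedly to
\[
\sum_{e^{i\alpha_j}=e^{i\alpha_l}}|\varphi_{jl}|^2\le\sum_{j,l}|\varphi_{jl}|^2\re\frac{1-r^2}{1-r^2e^{i(\alpha_j-\alpha_l)}}=(1-r^2)\sum_{t\ge0}r^{2t}\tr(\varphi U^{-t}\varphi U^t).
\]
Taking expectations proves the lemma.
\end{proof}

From now on put
\[
\eta=R^{-1/2},\qquad r=1-\eta,\qquad \varepsilon=\eta+\delta_R .
\]
Since $\Var_\cG(f)\le4$ and $\fh\le D$, we may assume that $\varepsilon<1$ and that $R$ is so large that $4r^R/\eta\le\eta$.

Lift $\theta$ and $\varphi$ to the universal covering tree of $\mG$. The quantities $\tau_b,H_b,I_b,g_b,\dots$ of Section~\ref{sec:trees} are invariant under deck transformations, so they are functions of $b\in\mB$. The lifted phases are periodic rather than independent. Shift invariance nevertheless holds for them, and Lemma~\ref{lem:rec}~(ii) gives
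\begin{equation}\label{eq:meanI}
\EE I_b=1\qquad(b\in\mB).
\end{equation}

\begin{lemma}\label{lem:compare}
\begin{enumerate}[(i)]
\item $J_r\le\Av[\varphi_bI_bg_b]+2\varepsilon$.
\item If $b$ is $R$-tree-like, then $\PP(\tau_b\le x)\le Cx^s$ for $x\ge\eta$, and $\EE I_b^{1+s/2}\le C$.
\item $\EE\big||\mB|^{-1}\sum_b\varphi_bI_b\big|\le C\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $b$ is $R$-tree-like and $t\le R$, then $U^t\one_b$ is the same on $\mG$ and on the cover, and it involves only the phases in the $R$-neighbourhood of $b$.

(i) By Lemma~\ref{lem:rec}~(ii) and shift invariance,
\[
\EE[I_bg_b]=(1-r^2)\sum_{t\ge0}r^{2t}\,\EE\langle U^t\one_b,\varphi U^t\one_b\rangle ,
\]
with $U$ acting on the cover. The same expression on $\mG$ differs from this by at most $2r^{2R}\le2\eta$ if $b$ is $R$-tree-like, and by at most $2$ otherwise.

(ii) The phases in the $R$-neighbourhood of a lift of $b$ are independent. Keep them, and replace all other phases on the cover by new independent ones. By the series in \eqref{eq:half} and in Lemma~\ref{lem:rec}~(ii), this changes $\tau_b$ and $I_b$ by at most $4r^R/\eta\le\eta$. Now apply Proposition~\ref{prop:power}.

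(iii) Let $\hat I_b=2\re((1-rU)^{-1})_{bb}-1$, with $U$ acting on $\mG$. Then $\hat I_b\ge0$ and $\EE\hat I_b=1$. Moreover $|I_b-\hat I_b|\le\eta$ if $b$ is $R$-tree-like. Thus $\Av|I_b-\hat I_b|\le2\varepsilon$.

The variable $X=|\mB|^{-1}\sum_b\varphi_b\hat I_b$ has mean zero. Changing one phase changes $(1-rU)^{-1}$ by a matrix of rank at most $2$ and norm at most $2/\eta$. So it changes $X$ by at most $8/(\eta|\mB|)$, and the Efron--Stein inequality gives $\EE X^2\le C/(\eta^2|\mB|)$. Since $\delta_R<1$, some edge is $R$-tree-like, and therefore $|\mB|\ge2^R$. Hence $\EE|X|\le C\eta$.
\end{proof}

Lemma~\ref{lem:rec}~(i) says that $H$ is almost harmonic for a non-backtracking random walk which follows the current of the wave. A walk of this kind was used for discrete graphs by Anantharaman and Sabri \cite{AS}. We only need one energy estimate for it, which holds for all phases. For distinct edges $c,c'$ starting at a vertex $\mv$ put
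\[
\mu(c,c')=\frac{4y_cy_{c'}}{|Y_\mv|^2},\qquad \mathcal E_\mv=\sum_{c\ne c'}\mu(c,c')\big(H_{c'}-H_{\bar c}^+\big)^2,
\]
where $Y_\mv$ is the sum of $Y_c$ over all $c$ starting at $\mv$, and the sum in $\mathcal E_\mv$ runs over ordered pairs.

\begin{lemma}\label{lem:energy}
$\sum_{\mv\in\mV}\mathcal E_\mv\le4\eta\sum_{c\in\mB}I_c$.
\end{lemma}

\begin{proof}
Let $\mu_c=\sum_{c'\ne c}\mu(c,c')$. Lemma~\ref{lem:rec}~(i) for the edge $\bar c$ gives
\[
\sum_{c'\ne c}y_{c'}=\frac{\tau_{\bar c}}{|1+\rho_{\bar c}|^2},\qquad
Y_\mv=\frac{1-\zeta_c}{1+\zeta_c}+\frac{1-\rho_{\bar c}}{1+\rho_{\bar c}}=\frac{2(1-w_c)}{(1+\zeta_c)(1+\rho_{\bar c})}.
\]
Hence $\mu_c=\tilde\tau_c\tau_{\bar c}/|1-w_c|^2$. It follows that
\[
\mu_c(1-\kappa_c)=\frac{r^2\tau_c\tau_{\bar c}}{|1-w_c|^2}\le\mu_{\bar c},\qquad
\mu_c\kappa_c\le\frac{2(1-r^2)\tau_{\bar c}}{|1-w_c|^2}\le4\eta I_c ,
\]
where we used $\tau_{\bar c}\le1-|w_c|^2$. The same lemma shows that $H_{\bar c}^+$ is the mean of $H_{c'}$ for the weights $\mu(c,c')/\mu_c$. Since $\mu$ is symmetric,
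\[
\sum_\mv\mathcal E_\mv=\sum_c\mu_cH_c^2-\sum_c\mu_{\bar c}(H_c^+)^2 .
\]
By convexity $H_c^2\le\kappa_c+(1-\kappa_c)(H_c^+)^2$. So the right-hand side is at most $\sum_c\mu_c\kappa_c\le4\eta\sum_cI_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:QE}]
For a vertex $\mv$ let
\[
\mathcal H(\mv)=\{H_c,\,H_{\bar c}^+ : c\text{ starts at }\mv\}\subset[-1,1],
\]
and let $\osc(\mv)$ be the diameter of this set. Since $\mv$ has degree at least three, any two elements of $\mathcal H(\mv)$ are linked by at most three differences $H_{c'}-H_{\bar c}^+$ with $c\ne c'$.

Put $x=\varepsilon^{1/8}\ge\eta$, and call $\mv$ \emph{good} if $\tau_c>x$ for all $c$ starting at $\mv$. At a good vertex $y_c\ge x/4$ and $|Y_c|\le4/x$, so that $\mu(c,c')\ge x^4/(64D^2)$. Therefore $\osc(\mv)\le Cx^{-2}\mathcal E_\mv^{1/2}$ at good vertices. By Lemma~\ref{lem:compare}~(ii), the expected proportion of edges with $\tau_c\le x$ is at most $\delta_R+Cx^s\le C\varepsilon^{s/8}$. Together with Lemma~\ref{lem:energy}, \eqref{eq:meanI} and the Cauchy--Schwarz inequality, this gives
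\begin{equation}\label{eq:osc}
\frac1{|\mB|}\EE\sum_\mv\osc(\mv)\le Cx^{-2}\eta^{1/2}+C\varepsilon^{s/8}\le C\varepsilon^{s/8}.
\end{equation}
Similarly, $|H_c-H_c^+|\le2\kappa_c\le\min\{2,8\eta/\tau_c\}$ yields
\begin{equation}\label{eq:step}
\Av|H_c-H_c^+|\le C\varepsilon^{s/8}.
\end{equation}

For each vertex fix an edge $c(\mv)$ starting at $\mv$ and put $F(\mv)=H_{c(\mv)}$. If $c$ leads from $\mv$ to $\mw$, then $H_c\in\mathcal H(\mv)$ and $H_c^+\in\mathcal H(\mw)$. Hence
\[
|F(\mv)-F(\mw)|\le\osc(\mv)+|H_c-H_c^+|+\osc(\mw).
\]
Let $\bar F\in[-1,1]$ be the smallest median of $F$; it depends on the phases. Applying the definition of $\fh$ to the level sets of $F$ gives
\[
\sum_\mv|F(\mv)-\bar F|\le\frac1\fh\sum_{\mv\mw\in\mE}|F(\mv)-F(\mw)| .
\]
If $b$ starts at $\mv$, then $g_b$ lies in the convex hull of $\mathcal H(\mv)$ by Lemma~\ref{lem:rec}~(ii). So \eqref{eq:osc}, \eqref{eq:step} and $\fh\le D$ imply
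\begin{equation}\label{eq:const}
\Av|g_b-\bar F|\le C\fh^{-1}\varepsilon^{s/8}.
\end{equation}

By Lemma~\ref{lem:compare}~(i) and (iii),
\[
J_r\le2\varepsilon+\EE\Big[\bar F\,\frac1{|\mB|}\sum_b\varphi_bI_b\Big]+\Av\big[I_b|g_b-\bar F|\big]\le C\varepsilon+\Av\big[I_b|g_b-\bar F|\big].
\]
In the last term, the edges which are not $R$-tree-like contribute at most $2\delta_R$, by \eqref{eq:meanI}. For the others we use H\"older's inequality, Lemma~\ref{lem:compare}~(ii) and $|g_b-\bar F|\le2$. They contribute at most $C(\Av|g_b-\bar F|)^{s/(2+s)}$. With \eqref{eq:const} we arrive at
\[
J_r\le C\fh^{-1}\varepsilon^{s^2/24}.
\]
Since $\varepsilon\le2(1/R+\delta_R)^{1/2}$, Lemma~\ref{lem:reduce} completes the proof with $c=s^2/48$.
\end{proof}

\begin{remark}
The upper bound on the degrees is used throughout, so the case of complete graphs is not settled here. The exponent $c$ is very small, and we do not expect the rate to be optimal.
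\end{remark}

\section{Metric graphs with many pendant edges}\label{sec:loc}

We prove Theorem~\ref{thm:loc} by the fractional moment method of Aizenman and Molchanov \cite{AM}. The pendant edges play the role of a strong Cauchy potential. Constants $C$ now depend on $d$, $m$ and $\Lambda$.

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Let $\mG_0=(\mV_0,\mE_0)$. Fix an edge $\me=\{b,\bar b\}$ of $\mG$, let $\mathsf X$ be the set of its endpoints in $\mV_0$, and put $\mathsf Y=\mV_0\setminus\mathsf X$. For an eigenfunction $\psi$ with phases $\theta=k\ell$, the vertex condition at $\mv\in\mathsf Y$ reads $\sum_{\mw\in\mV_0}Q_{\mv\mw}\psi(\mw)=0$. Here
\[
Q_{\mv\mv}=q_\mv+\sum_{\mv\mw\in\mE_0}\cot\theta_{\mv\mw},\qquad Q_{\mv\mw}=-\frac1{\sin\theta_{\mv\mw}}\quad(\mv\mw\in\mE_0),
\]
all other entries vanish, and $q_\mv$ is the sum of $-\tan\theta_{\me'}$ over the pendant edges $\me'$ at $\mv$. For $\mathsf W\subset\mathsf Y$ let $Q_{\mathsf W}$ be the principal submatrix on $\mathsf W$. For the moment we exclude the closed null set $\mathcal N$ of phases at which $\sin2\theta_{\me'}=0$ for some $\me'\ne\me$, or at which some $Q_{\mathsf W}$ is singular. Neither $\mathcal N$ nor the matrices $Q_{\mathsf W}$ involve $\theta_\me$.

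For distinct $\mv,\mv'\in\mathsf W$ the Schur complement formula gives
\[
(Q_{\mathsf W}^{-1})_{\mv\mv'}=-(Q_{\mathsf W}^{-1})_{\mv\mv}\sum_{\mw\in\mathsf W\setminus\{\mv\}}Q_{\mv\mw}\,(Q_{\mathsf W\setminus\{\mv\}}^{-1})_{\mw\mv'} .
\]
Iterating it, we find for $\mv\in\mathsf Y$
\[
\psi(\mv)=\sum_{\mathsf p}\psi(\mv_0)\,\Gamma(\mathsf p),\qquad \Gamma(\mathsf p)=\prod_{i=1}^j\frac{(Q_{\mathsf Y_i}^{-1})_{\mv_i\mv_i}}{\sin\theta_{\mv_{i-1}\mv_i}} .
\]
The sum runs over the paths $\mathsf p=(\mv_0,\dots,\mv_j)$ in $\mG_0$ with $\mv_0\in\mathsf X$, distinct $\mv_1,\dots,\mv_j\in\mathsf Y$ and $\mv_j=\mv$. We have put $\mathsf Y_i=\mathsf Y\setminus\{\mv_1,\dots,\mv_{i-1}\}$.

For uniform phases the $q_\mv$ are independent Cauchy variables of scale $m$, so their densities are at most $1/(\pi m)$. The $i$-th numerator in $\Gamma(\mathsf p)$ has the form $(q_{\mv_i}+\xi)^{-1}$ with $\xi$ real and not depending on $q_{\mv_i}$, and the later factors do not involve $q_{\mv_i}$. We integrate over $q_{\mv_1},\dots,q_{\mv_j}$ in this order, and then over the phases on $\mE_0$. This gives
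\[
\EE|\Gamma(\mathsf p)|^{1/2}\le(C_0m^{-1/2})^j
\]
with an absolute constant $C_0$. Define
\[
\Xi=\sum_{j\ge R}\ \sum_{\mathsf p=(\mv_0,\dots,\mv_j)}|\Gamma(\mathsf p)|\sum_{\me'\ni\mv_j}\frac1{|\sin2\theta_{\me'}|}.
\]
There are at most $2d^j$ paths of length $j$. Choose $m_0$ with $dC_0^{1/2}m_0^{-1/4}\le1/2$. Subadditivity of the fourth root and the Cauchy--Schwarz inequality give $\EE\,\Xi^{1/4}\le C2^{-R}$.

By \eqref{eq:ampl}, the amplitudes on an edge $\me'$ are bounded by a constant times $|\sin2\theta_{\me'}|^{-1}$ times the sum of $|\psi|$ over its endpoints in $\mV_0$. Also $|\psi|\le|a_b|+|a_{\bar b}|\le2$ on $\mathsf X$ if $\psi$ is normalized and $k$ is large. So the mass of $\psi$ on the edges at distance at least $R$ from $\me$ is at most $\min\{1,C\Xi^2\}$.

Let $g=\min\{1,\Xi^{1/4}\}$ outside $\mathcal N$ and $g=1$ on $\mathcal N$. For large $n$ we obtain
\[
M_n(\me)\sum_{\me':\,\dist(\me,\me')\ge R}M_n(\me')\le C\,g(k_n\ell)\big(|(a_n)_b|^2+|(a_n)_{\bar b}|^2\big).
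\]
The function $g$ is upper semicontinuous and does not depend on $\theta_\me$. It therefore lies below a trigonometric polynomial $\tilde g$ which does not depend on $\theta_\me$ and has mean at most $C2^{-R}$. For $t>0$ every monomial of $(U^t)_{bb}$ and of $(U^t)_{\bar b\bar b}$ contains a positive power of $e^{i\theta_\me}$. Hence Lemma~\ref{lem:average} applies to $A=\tilde g\,(\one_b\one_b^*+\one_{\bar b}\one_{\bar b}^*)$. Summing the result over $\me$ proves the stated bound.

For the last assertion, fix $R$ with $C2^{-R}\le1/2$. Each edge has boundedly many edges within distance $R$, and $\sum_\me M_n(\me)=1$. So the averages over $n\le N$ of $\sum_\me M_n(\me)^2$ are eventually bounded below by some $c_0=c_0(d,m,\Lambda)>0$. Let $f$ take independent random values $\pm1$ on the edges. Then the mean of $|\int f|\psi_n|^2-\bar f|^2$ over $f$ is
\[
\sum_\me\Big(M_n(\me)-\frac{\ell_\me}{|\cG|}\Big)^2\ge\sum_\me M_n(\me)^2-\frac{2\Lambda}{|\mE|}.
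\]
Thus one of these finitely many functions satisfies $\Var_\cG(f)\ge c_0-2\Lambda/|\mE|$.
\end{proof}

\appendix
\section{A lemma on spectral averages}

Rational independence enters only through the following lemma. It is a one-sided form of the passage from spectral averages to averages over phases \cite{BaG,BeW,ABB2}. We include a proof which allows multiple eigenvalues.

\begin{lemma}\label{lem:average}
Let $A(\theta)$ be a trigonometric polynomial whose values are positive semidefinite $\mB\times\mB$ matrices. Assume that $\EE\tr(AU^t)=0$ for all integers $t\ne0$. Then, with an absolute constant $C$,
\[
\limsup_{N\to\infty}\frac1N\sum_{n\le N}\langle a_n,A(k_n\ell)a_n\rangle\le C\Lambda\,\frac{\EE\tr A}{|\mB|}.
\]
\end{lemma}

\begin{proof}
Let $\Pi_k$ be the orthogonal projection onto $\ker(1-U(k\ell))$. For large $k$ the map $\psi\mapsto a$ has norm at most $\sqrt2$ on the eigenspace, by \eqref{eq:mass}. Hence $\sum_{n:\,k_n=k}a_na_n^*\le2\Pi_k$.

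By analytic perturbation theory \cite[Ch.~II, \S6]{Kato}, the matrices $U(k\ell)$ have eigenvalues $e^{i\alpha_j(k)}$ and orthonormal eigenvectors $u_j(k)$ which are analytic in $k\in\mathbb R$. Differentiation gives $\alpha_j'=\langle u_j,\ell u_j\rangle\in[1,\Lambda]$.

Fix a Schwartz function $\chi\ge0$ with $\chi\ge1$ on $[0,1]$ and compactly supported Fourier transform. For $\sigma\in(0,1)$ and $K>0$ put
\[
L_\sigma=\int_{\mathbb R}\chi(k/K)\sum_{t\in\mathbb Z}\sigma^{|t|}\tr\big(A(k\ell)U(k\ell)^t\big)\,dk .
\]
The sum over $t$ equals $\sum_j\mathcal P_\sigma(\alpha_j)\langle u_j,Au_j\rangle$, where the Poisson kernel $\mathcal P_\sigma\ge0$ converges to $2\pi\sum_{l\in\mathbb Z}\delta_{2\pi l}$. Therefore
\[
\liminf_{\sigma\to1}L_\sigma\ge\frac{2\pi}\Lambda\sum_{0<k\le K}\tr\big(A(k\ell)\Pi_k\big).
\]

On the other hand, $\tr(A(k\ell)U(k\ell)^t)$ is a finite linear combination of exponentials $e^{ik\,\nu\cdot\ell}$, where $\nu\in\mathbb Z^{\mE}$ and $|\nu\cdot\ell|\ge|t|-C_A$ for a constant $C_A$ depending on $A$ and $\ell$. By rational independence, $\nu\cdot\ell=0$ only for $\nu=0$. Hence the frequencies with $\nu\ne0$ are bounded away from zero, uniformly in $t$. For all large $K$, independently of $\sigma$, only the terms with $\nu=0$ contribute to $L_\sigma$. The hypothesis then gives $L_\sigma=K\,\EE\tr A\int\chi$.

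Finally take $K=k_N$. Weyl's law gives $k_N/N\to\pi/|\cG|\le2\pi/|\mB|$, and the lemma follows with $C=2\int\chi$.
\end{proof}

\end{document}
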